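\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{conjone}{Conjecture C1 {\rm (Density Hypothesis)}}
\newtheorem*{conjtwo}{Conjecture C2 {\rm (Montgomery, 1971)}}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\def\E{\mathbb E}
\def\Av{\mathop{\rm Av}}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\s{\mathbf s}
\def\la{\lessapprox}
\def\ga{\gtrapprox}

\begin{document}

\title{The sharp mean value theorem for Dirichlet polynomials, and the difference of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Maillet conjectured that every even number is a difference of two primes. Pintz \cite{Pin1} found such differences in every interval $[x,x+x^\varepsilon]$ with $x$ large, and later \cite{Pin2} in intervals of bounded length. His arguments do not count the representations, and they do not apply to sums. The older method which he recalls in \cite{Pin1} does both. It needs the formula
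\beq\label{pnt}
\psi(x+x^{\vartheta})-\psi(x)\sim x^{\vartheta}
\eeq
for all $x$ when $\vartheta>\vartheta_1$, and for almost all $x$ when $\vartheta>\vartheta_2$. These two exponents are themselves among the basic quantities in the study of the difference of primes.

Let $N(\sigma,T)$ count the zeros of $\zeta(s)$ with $\Re s\ge\sigma$, $|\Im s|\le T$. A bound $N(\sigma,T)\ll T^{A(1-\sigma)+\varepsilon}$ gives $\vartheta_1=1-1/A$ and $\vartheta_2=1-2/A$. Huxley \cite{Hux} obtained $A=12/5$ in 1972. Guth and Maynard \cite{GM} obtained $A=30/13$ in 2024, hence $\vartheta_1=17/30$ and $\vartheta_2=2/15$. The goal is

\begin{conjone}
$N(\sigma,T)\ll T^{2(1-\sigma)+\varepsilon}$ for $1/2\le\sigma\le1$.
\end{conjone}

Bourgain \cite{Bou2} proved C1 for $\sigma\ge25/32$. All these results rest on estimates for
\[
S(t)=\sum_{N<n\le2N}a_nn^{-it},\qquad G=\sum_{N<n\le 2N}|a_n|^2 ,
\]
and C1 would follow from

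\begin{conjtwo}
For $2\le p\le4$ and arbitrary complex $a_n$,
$\int_0^T|S(t)|^pdt\ll N^\varepsilon(N^{p/2}+T)G^{p/2}$.
\end{conjtwo}

This is classical for $T\le N$ and for $T\ge N^2$ \cite{Mon}. In between, Bourgain \cite{Bou1} showed that it is false, by taking coefficients supported on a short interval. Our main result gives the true order of magnitude throughout that range. It says that his example is the worst one.

\begin{thm}\label{t1}
Let $N\le T\le N^2$, $p\ge2$ and $\varepsilon>0$. For arbitrary complex $a_n$,
\beq\label{mv}
\int_0^T|S(t)|^p\,dt\ll_{p,\varepsilon}N^\varepsilon
\Bigl(N^{p/2}+T\bigl(N/\sqrt T\bigr)^{p/2-1}\Bigr)G^{p/2}.
\eeq
For all such $N,T,p$ this is best possible apart from the factor $N^\varepsilon$.
\end{thm}

We deduce it from

\begin{thm}\label{t2}
Let $N,T\ge2$. If $|S(t)|\ge V$ at $R$ points of $[0,T]$ with mutual distances at least $1$, then
\beq\label{lv}
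R\ll_\varepsilon(NT)^\varepsilon\bigl(NGV^{-2}+T^{1/2}NG^2V^{-4}+TG^2V^{-4}\bigr).
\eeq
\end{thm}

For $|a_n|\le1$ the bound of \cite{GM} is $N^2V^{-2}+N^{18/5}V^{-4}+TN^{12/5}V^{-4}$, up to $T^\varepsilon$. It agrees with \eqref{lv} at $T=N^{6/5}$, and its coefficient of $V^{-4}$ is larger for every other $T$. The term $T^{1/2}N^3V^{-4}$ already occurs, among others, in the refined estimates of \cite{GM}. Cossaboom \cite{Cos} extended the bound of \cite{GM} to coefficients bounded in $\ell^q$-mean with $q\ge8/3$. Theorem~\ref{t2} assumes nothing about the coefficients.

\begin{thm}\label{t3}
We have
\[
N(\sigma,T)\ll_\varepsilon
\begin{cases}
T^{3(1-\sigma)/(2\sigma)+\varepsilon},&3/4\le\sigma\le1,\\
T^{(5-6\sigma)/(4-4\sigma)+\varepsilon},&1/2\le\sigma\le3/4.
\end{cases}
\]
In particular C1 holds for $\sigma\ge3/4$, and $A=9/4$ is admissible.
\end{thm}

The first bound was known for $\sigma\ge23/29$ \cite{Ker}. The second improves on Ingham's for $\sigma>2/3$. The recently announced zero-free half-plane $\Re s>7/8$ \cite{OAI} does not reach the critical values of $\sigma$, and we do not use it.

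\begin{thm}\label{t4}
Formula \eqref{pnt} holds for all $x\to\infty$ if $5/9<\vartheta<1$, and for almost all $x$ if $1/9<\vartheta<1$. If $\varepsilon>0$ is small, $Y=x^{5/9+\varepsilon}$ and $x^{5/81+\varepsilon}\le H\le x^{1/2}$, then for either sign
\beq\label{gm}
\sum_{x<h\le x+H}\ \sum_{Y<n\le2Y}\Lambda(n)\Lambda(h\pm n)\sim HY .
\eeq
\end{thm}

Sieve methods give lower bounds in shorter intervals, with exponents $0.525$ \cite{BHP} and $0.52$ \cite{Li} for all $x$, and $1/20$ \cite{Jia} for almost all $x$. We do not improve those. Maillet's conjecture, C1 for $\sigma<3/4$, and the form of C2 for bounded coefficients remain open.

The proof of Theorem~\ref{t2} studies the matrix $(a_{z\cdot w})$, where $z$ runs over part of a random plane lattice and $w$ over part of its dual. If the fourth moment of $S$ is too large, this matrix has a component of low rank. We show that the component survives the passage to a neighbouring lattice, and use this to build a longer sequence with the same structure. After boundedly many steps the structure can be identified by Poisson summation.

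Several ingredients have ancestors. The linear relation between three lattice points produces the rational affine maps of \cite{GM}. The use of characters to average over neighbours recalls the amplification of \cite{DFI}, and the treatment of exceptional characters follows \cite{MR}. Passing to longer and longer scales is in the spirit of \cite{Wal}. The decomposition in Section~4 is of the Hahn--Banach type described in \cite{Gow}, and Lemma~\ref{tail} is a form of Huxley's reflection principle.

\section{Notation and lemmata}

We work along a sequence $T\to\infty$ and pass to subsequences freely. Everything may depend on $T$, except $\varepsilon$ and constants called $C,C',\dots$. We write $A\la B$ for $A\le T^{o(1)}B$, and $\Av$ for an average.

Let $\sqrt T\le N\le T^{O(1)}$. A sequence $\beta$ has \emph{length} $N$ if it is supported on integers $n\asymp N$. We put $\beta_x=0$ for $x\notin\Z$, and
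\[
D=N/\sqrt T,\qquad \|\beta\|^2=N^{-1}\sum|\beta_n|^2 .
\]

A lattice $X\subset\R^2$ has \emph{density} $P$ if its covolume is $1/P$. Its dual is $X^*$. The symbol $\E$ is the expectation for the $SL_2(\R)$-invariant probability measure on the lattices of a given density.

A \emph{cell} is a triple $(X,z,w)$ with $z$ primitive in $X$, $w$ primitive in $X^*$, $z_1,w_1>0$ and $m=z\cdot w>0$. The vector $w^\perp=P^{-1}(-w_2,w_1)$ is primitive in $X$, and $P\det(z,w^\perp)=m$. Hence
\[
w^\perp\equiv\xi z\pmod{mX}
\]
for a unique $\xi\in(\Z/m\Z)^*$, and $X$ is generated by $z$ and $(w^\perp-\xi z)/m$. So the cell is determined by $P,m,\xi$ and its \emph{position} $\s=(z_1,z_2,y)$, where $y=Tw_2/w_1$. A real matrix $g$ with $\det g>0$ sends it to the cell $(gX,gz,g^{-\top}w)$, which has the same $m$ and $\xi$.

By Siegel's formula \cite{Sie} the primitive vectors $z$ have intensity $P\,dz/\zeta(2)$. Given $z$, the $w$ with prescribed $m,\xi$ form a uniformly shifted progression of spacing $mP|z|$ on the line $z\cdot w=m$. Therefore
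\beq\label{cell}
\E\sum_{\rm cells}f=\frac1{\zeta(2)T}\sum_m\varphi(m)\Av_\xi\int f\,d\varrho(\s),
\qquad d\varrho=\frac{dz_1\,dz_2\,dy}{(z_1+z_2y/T)^2}.
\eeq
The measure $\varrho$ is $SL_2(\R)$-invariant.

The \emph{window} of size $C$ consists of the two sets
\begin{align*}
\mathcal A_C&=\{z:\ 1/C\le z_1\le C,\ |z_2|\le C\},\\
\mathcal B_C&=\{w:\ N/C\le w_1\le CN,\ |w_2|\le CN/T\}.
\end{align*}
Our basic object is the random matrix
\[
\Psi=\Psi(\beta)=\bigl(D^{-1}\beta_{z\cdot w}\bigr).
\]
Its rows are the primitive $z\in X\cap\mathcal A_C$, and its columns are the primitive $w\in X^*\cap\mathcal B_C$. There are $T^{O(1)}$ of each. We always take $C$ large in terms of the constants in $n\asymp N$. For random matrices let
\[
\|M\|_p^p=\E\,{\rm tr}(M^*M)^{p/2},\qquad \langle M,M'\rangle=\E\sum M(z,w)\overline{M'(z,w)},
\]
\[
U(M)=\E\sum_{z\ne z',\,w\ne w'}M(z,w)\overline{M(z',w)}M(z',w')\overline{M(z,w')} .
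\]
We put $\nu(\beta;P)=U(\Psi)$. By \eqref{cell}, $\|\Psi\|_2\ll\|\beta\|$.

\begin{lemma}\label{row}
Let $\|\beta\|\le1$. Fix $P$, a position with $z\in\mathcal A_C$ and $y\ll1$, and $m$ with $N\ll m\le T^{O(1)}$. Then
\[
\Av_\xi D^{-2}\sum_{w'}|\beta_{z\cdot w'}|^2\la1/P,
\]
where $w'$ runs over the vectors of $X^*\cap\mathcal B_C$ not parallel to $w$. If $m\asymp N$, then also $\Av_\xi\sum_{z'\ne z}|\Psi(z',w)|^2\la P/D^2$.
\end{lemma}

\begin{proof}
The vector $w'$ is determined by $n=z\cdot w'$ and $j=\det(w,w')/P$. Here $j$ is a non-zero integer, $j\ll mN/(TP)$ and $j\equiv\xi n\pmod m$. For given $j,n$ this congruence holds for a proportion $\la(j,m)/m$ of the $\xi$. Now use $\sum_{j\le J}(j,m)\le J\tau(m)$. The second bound is proved in the same way, with $j=P\det(z,z')\ll P$.
\end{proof}

By \eqref{cell}, it follows that for $\|\beta\|\le1$
\beq\label{pairs}
\E\sum|\Psi(e)|^2|\Psi(e')|^2\la1/P+P/D^2,
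\eeq
where the sum is over distinct entries $e,e'$ in a common row or column.

\begin{lemma}\label{fourth}
Let $P=D$, $\|\beta\|\la1$, $a_n=\beta_n\varphi(n)/n$ and $A(t)=N^{-1}\sum a_nn^{-it}$. Then
\[
\int_{-T}^T|A(t)|^4dt\la D^{-1}+\sup_MU(M),
\]
where $M$ is obtained from $\Psi$ by restricting $y$ to an interval, possibly empty.
\end{lemma}

\begin{proof}
Let $\Phi(x)=\int_{-T}^Tc(t)x^{-it}dt$ with $\int|c|^2=1$, and let $J=[P]$. Put
\[
\Sigma=\E\sum\Phi\Bigl(\frac{z\cdot w}{z'\cdot w}\Bigr)\Psi(z,w)\overline{\Psi(z',w)},
\]
summed over cells with $1\le z_1\le2$, $|z_2|,|y|\le1$ and over primitive $z'$ with $1\le P\det(z,z')\le J$. The argument of $\Phi$ is $(z_1+z_2y/T)/(z_1'+z_2'y/T)$. Given $z$, the vectors $z'$ with a given determinant are uniformly distributed on a line. Hence for each $y$ this kernel in $(z,z')$ has $\|\cdot\|_2\ll P$. So has its $y$-derivative, since $|t|\le T$. Partial summation in $y$, Cauchy's inequality and \eqref{pairs} give
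\[
|\Sigma|^2\la P^2\bigl(D^{-1}+\sup U(M)\bigr).
\]

On the other hand, write $z=(n,b)$ and $z'=(n',b')$ in a basis of $X$ with second vector $w^\perp$. By \eqref{cell},
\[
\Sigma=c_0N^{-2}\sum_{n,n'}\beta_n\overline{\beta_{n'}}\,\Phi(n/n')\,r(n,n'),\qquad c_0\asymp1 .
\]
Here $r(n,n')$ counts the pairs $(b,b')$ modulo $\Z(n,n')$ with $(b,n)=(b',n')=1$ and $1\le nb'-n'b\le J$. With $k=(n/d,n'/d')$, M\"obius inversion gives
\begin{align*}
r(n,n')&=\sum_{d\mid n,\ d'\mid n'}\mu(d)\mu(d')\,k\Bigl[\frac J{dd'k}\Bigr]\\
&=J\frac{\varphi(n)\varphi(n')}{nn'}+O\bigl(T^{o(1)}\min((n,n'),J)\bigr).
\end{align*}
The main term contributes $c_0J\int c|A|^2$.

For the error, fix $k$ and sum over $k\mid n$, $k\mid n'$, dividing the range of $\log(n/n')$ into intervals of length $1/T$. The maxima of $|\Phi|^2$ on these intervals have sum $O(T)$. If $n_1/n_2$ and $n_3/n_4$ belong to one interval, then $n_1n_4-n_2n_3$ is $O(D^2)$ and is divisible by $k^2$. By Cauchy's inequality and the divisor bound,
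\[
\sum_{k\mid n,\ k\mid n'}|\beta_n\beta_{n'}\Phi(n/n')|\la\sqrt T\,(1+D/k)\sum_{k\mid n}|\beta_n|^2 .
\]
The total error in $\Sigma$ is thus $\la\sqrt TD/N=1$. The lemma follows by duality.
\end{proof}

We next describe the structure which will account for a large value of $\nu$. Choose, uniformly at random, an isomorphism $z\mapsto\bar z$ from $X/qX$ to $(\Z/q\Z)^2$. Define $\bar w$ by $\bar z\cdot\bar w\equiv z\cdot w$. This choice is included in $\E$.

A \emph{global function} is a function $F(z,\bar z)$ supported on some $\mathcal A_C$, or $H(w,\bar w)$ supported on some $\mathcal B_C$, with $q\le T^{O(1)}$. It does not otherwise depend on $X$, and it vanishes on imprimitive residues. We regard $F$ as a row vector and $H$ as a column vector. Their norms $\|F\|_2,\|H\|_2$ are comparable to $P^{1/2}\|F\|_{L^2}$ and $P^{-1/2}\|H\|_{L^2}$. We call $F$ \emph{tame} if its size and its variation along every line are $T^{O(1)}$.

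\begin{lemma}\label{var}
Let $P\le D$ and $\|\beta\|\le1$. Let $F$ be tame and supported on $\mathcal A_C$, with $\|F\|_2\le1$. Then there is a global $H$ with $\|H\|_2\le1$ and
\[
|\E\,F\Psi H|^2\ge\|F\Psi\|_2^2-T^{o(1)}/P .
\]
\end{lemma}

\begin{proof}
Condition on $w$, $\bar w$ and $\bar e_2$, where $e_2=w^\perp$. Complete $e_2$ to a basis by a vector $e_1=w/|w|^2+\lambda e_2$ such that $\bar e_1$ is a fixed solution of $\bar e_1\cdot\bar w=1$. Then $\lambda$ is uniformly distributed modulo $q$, and
\[
(F\Psi)(w)=D^{-1}\sum_n\beta_n\sum_{(k,n)=1}F(ne_1+ke_2,\,n\bar e_1+k\bar e_2).
\]
The mean over $\lambda$ is unchanged when $\bar e_2$ is multiplied by a unit, so it is a global function of $(w,\bar w)$. Take $H$ proportional to its conjugate. It remains to show that the variance in $\lambda$, summed over $w$, has expectation $\la1/P$.

Remove the condition $(k,n)=1$ by M\"obius inversion. The terms with $d\mid k$ and $n=dn'$ give $D^{-1}\sum_{n'}\beta_{dn'}f_{n'}(n'\lambda)$, where each $f_{n'}$ has period $q$. As $F$ is tame, the Fourier modes of $f_{n'}$ beyond $T^{O(1)}$ may be ignored. A given non-zero frequency then comes from $\la1$ values of $n'$. At most one $k$ contributes to $f_{n'}$, because $|e_2|\gg\sqrt T$. So the total variance of these terms is
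\[
\la D^{-2}\,\E\sum_w\sum_{z\in dX}|\beta_{z\cdot w}F(z,\bar z)|^2\ll\frac1{dPN}\sum_{d\mid n}|\beta_n|^2 .
\]
For the last step, note that the $z\in dX$ on a line $z\cdot w=n$ have spacing $d|w|/P$, and argue as for \eqref{cell}. The square roots of these bounds have sum $\la P^{-1/2}$, by Cauchy's inequality in $d$.
\end{proof}

A \emph{wave} of height $q(1+|\tau|/T)$ is a sequence
\[
\omega(n)=(1+|\tau|/T)^{-1/2}\,n^{i\tau}\sum_{b\bmod q}c_b\,e(bn/q),\qquad|c_b|\le1/q .
\]
The product of a wave with $1_{d\mid n}$ is again a wave, with modulus $[q,d]$.

\begin{lemma}\label{wave}
Let $F,H$ be global functions of norm at most $1$, and let $a_n=\beta_n\varphi(n)/n$. Then
$|\E\,F\Psi H|\la\sup_\omega|\sum a_n\omega(n)/n|$, the supremum being over all waves.
\end{lemma}

\begin{proof}
By \eqref{cell}, $\E F\Psi H=(\zeta(2)D)^{-1}\sum a_mh(m)$. Here $h(m)$ is the integral of $FH$ over $z\cdot w=m$ with respect to $dz\,dw/dm$, averaged over the primitive pairs with $\bar z\cdot\bar w\equiv m\pmod q$. Indeed $GL_2(\Z/q\Z)$ is transitive on these pairs. Their number is $c_q^{-1}q^3\prod_{p\mid(m,q)}(1-1/p)$ with $c_q\asymp1$. So the average equals
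\[
c_q\sum_{d\mid(m,q)}\frac{\mu^2(d)}{\varphi(d)}\sum_{r\mid q}\ \sum_{\substack{b\bmod r\\(b,r)=1}}e(-bm/r)\Av_{\bar z,\bar w}FH\,e(b\bar z\cdot\bar w/r),
\]
where the last average is over all residues.

Fix $r,b$ and apply Mellin inversion in $m$ to the integral of the last average. Write $z=z_1(1,x)$, so that $z\cdot w=z_1w_1(1+xy/T)$. The Mellin transform at $\tau$ is a bilinear form in the Mellin transforms of $F$ in $z_1$ and of $H$ in $w_1$. Its kernel is
\[
e(b\bar z\cdot\bar w/r)\,(1+xy/T)^{-i\tau}.
\]
The first factor has operator norm $1/r$. The second has norm $O((1+|\tau|/T)^{-1/2})$, by the standard $L^2$ bound for a phase with non-vanishing mixed derivative. By Plancherel, the product of the norms of the two transforms has $\tau$-integral $\ll D\|F\|_{L^2}\|H\|_{L^2}\ll D$. There are $\la1$ pairs $d,r$.
\end{proof}

\begin{lemma}\label{tail}
Let $N\le T$, let $\omega$ be a wave of height at most $D$, and fix $W\in C_c^\infty(0,\infty)$. Then $N^{-1}\sum W(n/N)\omega(n)n^{-it}=E_0(t)+E_1(t)$, where $\int|E_0|\ll1$ and
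\[
\int_{-T}^T|E_1(t)A(t)|^2dt\la D^{-2}
\]
for every $A(t)=N^{-1}\sum a_nn^{-it}$ with $a$ of length $N$ and $\|a\|\le1$.
\end{lemma}

\begin{proof}
Put $s=\tau-t$ and $T_1=T+|\tau|$. By Poisson summation the sum is
\[
(T/T_1)^{1/2}N^{is}\sum_{j\in\Z}c_j\int W(u)u^{is}e(jNu/q)\,du .
\]
Let $E_0$ be the term $j=0$. Of the other terms, only those with $|j|\la qT_1/N$ matter.

Consider $J\le\pm j<2J$. Substitute $u=x/|j|$, and separate the variables in $W(x/|j|)$ by Mellin inversion. The derivative tests give
\[
\int_{x\asymp J}x^{iv}e(\pm Nx/q)\,dx\ll J(q/NJ)^{1/2}
\]
uniformly in $v$. So the block is bounded by an average of expressions $(Tq/T_1NJ)^{1/2}|\sum_{J\le j<2J}c_j'j^{it}|$ with $c_j'\ll1/q$. Multiply by $\overline{A(t)}$ and apply the mean value theorem. The mean square is
\[
\la\frac{Tq}{T_1NJ}\,(T+JN)\,\frac J{q^2N}\la\frac T{N^2}.\qedhere
\]
\end{proof}

\section{Proof of the main proposition}

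\begin{prop}
Let $T^\varepsilon\le P\le\min(D,\sqrt T)$ and $\|\beta\|\le1$. Suppose that $\nu=\nu(\beta;P)\ga T^\varepsilon/P$.

{\rm(a)} If $|\beta_n|^2\le P$ for all $n$, then $|\E\,F\Psi H|^2\ga\nu$ for some global functions $F,H$ of norm at most $1$, with $F$ tame.

{\rm(b)} It is impossible that $P=D$ and that $\beta$ takes only the values $0$ and $b$, where $b\ge(PT^\varepsilon)^{1/2}$.
\end{prop}

Part (b) covers the sparse coefficients of Bourgain's example. Put $L=T^{\varepsilon/100}$. We prove (a) first for $N\ge T^3$. We then deduce it for length $N$ from the case of length $\asymp LN$. This needs $O(1/\varepsilon)$ steps, during which $P$ and $T$ stay fixed. The construction used in the inductive step will also prove (b).

\subsection*{Long sequences}

Let $N\ge T^3$, in case (a). By \eqref{pairs}, $\|\Psi\|_4^4=\nu+O(T^{o(1)}/P)$. Majorize $1_{\mathcal B_C}$ by $W(w)=W_0(w_1/N,Tw_2/N)$, where $W_0\ge0$ is a Schwartz function with compactly supported Fourier transform. Put
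\[
K(z,z')=D^{-2}\sum_{w\in X^*}W(w)\beta_{z\cdot w}\overline{\beta_{z'\cdot w}} .
\]
Then $K-\Psi\Psi^*$ is positive semidefinite, so $\|\Psi\|_4^4\le\langle\Psi\Psi^*,K\rangle$. The terms $z=z'$ contribute $\la1/P$, by Lemma~\ref{row} (whose proof allows the weight $W$) and $|\beta_n|^2\le P$.

Let $z\ne z'$. Write $\beta_n=\int_0^1\widehat\beta(x)e(nx)dx$, and apply Poisson summation in $w$. We obtain
\[
K(z,z')=\frac1{PD^2}\sum_{\substack{\rho,\rho'\in\mathbb Q/\Z\\ \rho z-\rho'z'\in X}}
\int W(w)B_\rho(z\cdot w)\overline{B_{\rho'}(z'\cdot w)}\,dw,
\]
where
\[
B_\rho(x)=\int_{|\eta|\le C'PT/N}\widehat\beta(\rho+\eta)e(x\eta)\,d\eta .
\]
The truncation is exact. Indeed the $w$-integral vanishes unless $|\eta z-\eta'z'|\ll T/N$, and $|\det(z,z')|\ge1/P$.

Since $z,z'$ are primitive, $\rho$ and $\rho'$ have the same denominator $q\ll P$. We detect $\rho z-\rho'z'\in X$ by averaging over $h\in(\Z/q\Z)^2$. Thus, off the diagonal, $K(z,z')=\int F(z)\overline{F(z')}\,d\mu(F)$, where $\mu$ is a positive measure on the tame global functions
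\[
F(z,\bar z)=1_{\mathcal A_C}(z)\sum_{\rho\text{ of denominator }q}e(\rho\,\bar z\cdot h)B_\rho(z\cdot w).
\]
The arcs about the $\rho$ are disjoint, as $P^3T=o(N)$. Hence
\[
\int\|F\|_2^2\,d\mu\ll D^{-2}\frac NT\sum_\rho\int|B_\rho|^2\ll1,
\qquad\text{while}\qquad\int\|\overline F\Psi\|_2^2\,d\mu\gg\nu .
\]
The mass of $\mu$ is $T^{O(1)}$, so we may discard the $F$ with $\|F\|_2<T^{-C''}$. We get a tame $F$ of norm $1$ with $\|F\Psi\|_2^2\gg\nu$. Lemma~\ref{var} gives (a).

\subsection*{Comparison of lattices}

Now assume the hypothesis of (a), or the situation which (b) excludes. All densities below lie between $P/L^2$ and $PL^2$. Errors $O(L^{20}/P)$ in expressions of degree four in $\beta$ are \emph{negligible}, and we suppress them. They are smaller than $\nu L^{-79}$.

In case (a) call every row and column \emph{active}. In case (b) call a row or column active if it has at least two non-zero entries. The sum \eqref{pairs} is negligible. So is $\E\sum|\Psi(e)|^4$ in case (a). In case (b), by \eqref{pairs}, so is $(b/D)^4$ times the expected number of active rows and columns.

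It follows that $U(M)\le U(\Psi)$ for every submatrix $M$ of $\Psi$. Moreover
\beq\label{act}
\|M\|_4^4=U(M)
\eeq
if all rows of $M$, or all its columns, are active, either for its own lattice or for one of the neighbouring lattices used below. For such $M$ the sums of the fourth powers of the row norms, and of the column norms, are negligible. The same holds if $\beta$ is restricted to a set of integers. Let $\dot\Psi$ be $\Psi$ with its inactive rows replaced by zero, and $\ddot\Psi$ be $\Psi$ with its inactive columns replaced by zero.

The letters $\ell,\ell'$ denote primes in $(L,2L]$ and $(2L,4L]$ respectively. Each primitive $z$ lies in exactly one sublattice $Y\subset X$ of index $\ell$. Two distinct rows lie in the same $Y$ only if $\ell$ divides the non-zero integer $P\det(z,z')$, and this happens for $O(1)$ primes $\ell$. So for a square matrix $K$ indexed by the rows, the matrix $K_\ell=\sum_Y1_YK1_Y$ satisfies
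\beq\label{res}
\Av_\ell\|K_\ell\|_2^2\ll\frac{\log T}L\|K\|_2^2+\E\sum_z|K(z,z)|^2 .
\eeq
The same holds for columns, and for $\ell'$. We also use the symmetry $\E_X\sum_{Y\subset X}=\E_Y\sum_{X\supset Y}$ of the Hecke correspondence.

If $\lambda$ runs over the eigenvalues of $MM^*$, let $\mathcal E_\theta(M)=\E\sum\min(\lambda,\theta)^2$. This does not increase on passing to a submatrix. Ky Fan's inequality for singular values gives $\mathcal E_\theta(M+M')\ll\mathcal E_\theta(M)+\mathcal E_\theta(M')$.

\begin{lemma}\label{comp}
{\rm(i)} Let $\Psi'$ be formed with another fixed window and a density $\asymp P$. Then $\mathcal E_\theta(\ddot\Psi')\ll\mathcal E_\theta(\dot\Psi)$ for all $\theta\le\infty$. In particular such changes affect $\nu$ only by a bounded factor. This holds at every density, and for restrictions of $\beta$.

{\rm(ii)} At every density $P'$ we have $\Av_\ell\nu(\beta1_{\ell\mid n};P')\la\nu(\beta;P')/L$, and likewise for $\ell'$.

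{\rm(iii)} If $P'\asymp P/L$ or $P'\asymp PL$, then $\nu(\beta;P')\la\nu$.
\end{lemma}

\begin{proof}
(i) Divide $\ddot\Psi'$ into $O(1)$ blocks, on each of which $z_1$, $z_2$, $w_1/N$ and $y$ vary little. If a block is not identically zero, two shears and a diagonal matrix move it into the original window and change the density to $P$. It then becomes the sum of a submatrix of $\dot\Psi$ and a matrix with at most one non-zero entry in each row. The latter is absent in case (a), and negligible by \eqref{act} in case (b).

(ii) The conditions $\ell\mid z\cdot w$ make the matrix block diagonal, with one block inside each $1_Y\Psi$. Apply \eqref{res} to $\dot\Psi\dot\Psi^*$.

(iii) Let $Y$ have density $P/\ell$, and form its matrix for $\beta1_{\ell\nmid n}$. Each column lies in $X^*$ for exactly one $X\supset Y$ of index $\ell$. If $\ell\nmid z\cdot w$, then $z$ is primitive in that $X$. So the matrix consists of $\ell+1$ blocks of columns, which are submatrices of the matrices $1_Y\Psi_X$. By Cauchy's inequality, \eqref{act} and \eqref{res},
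\[
\Av_\ell\nu(\beta1_{\ell\nmid n};P/\ell)\ll L\Av_\ell\|(\dot\Psi\dot\Psi^*)_\ell\|_2^2\la\nu .
\]
With (i) and (ii) this gives $\nu(\beta;P/L)\la\nu+\nu(\beta;P/L)/L$, as required. For $PL$ interchange rows and columns.
\end{proof}

\subsection*{The component of low rank}

Let $d(\theta)$ be the expected number of eigenvalues of $\dot\Psi\dot\Psi^*$ which are at least $\theta$. All eigenvalues are $T^{O(1)}$, and $d(\theta)\ll1/\theta$. Put $\kappa=(\log T)^{-1/2}$. Choose $\theta\in2^{\Z}$ to maximize $d(\theta)\theta^{2-\kappa}$, and write $d=d(\theta)$. Summing dyadically gives
\beq\label{cap}
\mathcal E_{\theta'}(\dot\Psi)\ll\kappa^{-1}(\theta'/\theta)^\kappa\,d\theta^2\qquad(\theta'>0).
\eeq
Taking $\theta'=T^{O(1)}$ shows first that $\theta\ge T^{-O(1)}$, and then that
\beq\label{dth}
\nu\la d\theta^2\ll\nu,\qquad\theta\ga\nu,\qquad1/d\ga\nu .
\eeq

For $X$ of density $P$, let $\Pi$ be the spectral projection of $\dot\Psi\dot\Psi^*$ on $[\theta,\infty)$. For a lattice $X'$ of any density $\asymp P$, form $\Psi'$ with the window of size $C'=10C$. Let $\Pi'$ be the spectral projection of $\ddot\Psi'^*\ddot\Psi'$ on $[\theta',\infty)$, where now $\theta'=\theta\exp(-(\log T)^{3/4})$. By Lemma~\ref{comp}(i) and \eqref{cap},
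\beq\label{low}
\|\Pi'\|_2^2\la d,\qquad\|\ddot\Psi'(1-\Pi')\|_4^4\ll d\theta^2(\log T)^{-10}.
\eeq
The projections are supported on the active rows and columns respectively. Since $\theta\Pi\le\dot\Psi\dot\Psi^*$, and similarly for $\Pi'$, the diagonal terms in \eqref{res} are small. Thus
\beq\label{pil}
\Av_\ell\|\Pi_\ell\|_2^2\la d/L,\qquad\Av_\ell\|\Pi'_\ell\|_2^2\la d/L .
\eeq

For a restriction $\alpha$ of $\beta$ to a set of integers, define
\[
\Theta(X,z,w)=\frac1D\sum_u\Pi(z,u)\alpha_{u\cdot w},\qquad
\Theta'(X',z,w)=\frac1D\sum_v\alpha_{z\cdot v}\Pi'(v,w).
\]
The first makes sense for any real vector $w$, and the second for any real vector $z$. We keep the names $\Theta,\Theta'$ for their values on cells. We write
\begin{align*}
\Xi(X,u,v)&=\Theta(X,u,v)&&\text{when $(X,u,\ell v)$ is a cell,}\\
\Xi'(X',u,v)&=\Theta'(X',u,v)&&\text{when $(X',\ell u,v)$ is a cell.}
\end{align*}
Let $\Theta^\#,\Theta'^\#$ be defined like $\Theta,\Theta'$, with $\Pi-\Pi_\ell$ and $\Pi'-\Pi'_\ell$ in place of $\Pi$ and $\Pi'$. All norms are taken over a window of large fixed size $C''$.

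As $0\le\Pi_\ell\le1$, Cauchy's inequality and \eqref{act} give
\[
\|\Theta\|_2^2\ll\|\Pi\|_2\,\nu(\alpha;P)^{1/2},\qquad
\|\Theta-\Theta^\#\|_2^2\ll\|\Pi_\ell\|_2\,\nu(\alpha;P)^{1/2}.
\]
In $\Xi$, the column $v$ involves only the rows in the sublattice $Y=\{z\in X:z\cdot v\in\Z\}$, and $v$ is primitive in $Y^*$. Hence $\|\Xi\|_2^2=\E\sum_Y{\rm tr}(1_Y\Pi1_YM_YM_Y^*)$, where $M_Y$ is a submatrix of $\Psi_Y(\alpha)$ with rows active for $X$. So
\[
\|\Xi\|_2^2\ll\|\Pi_\ell\|_2\bigl(L\,\nu(\alpha;P/\ell)\bigr)^{1/2}.
\]
The primed functions satisfy the symmetric bounds. By Lemma~\ref{comp} and \eqref{dth}--\eqref{pil} we obtain the following, on average over $\ell,\ell'$.

\begin{itemize}
\item[(A)] For $\alpha=\beta$, the squared norms of $\Theta,\Theta',\Xi,\Xi'$ are $\la d\theta$.
\item[(B)] For $\alpha=\beta1_{\ell'\mid n}$ they are $\la d\theta L^{-1/2}$. The same holds for $\Theta$ with $\alpha=\beta1_{\ell\mid n}$ or $\beta1_{\ell\ell'\mid n}$.
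\item[(C)] For $\alpha=\beta$ or $\beta1_{\ell'\mid n}$, the squared norms of $\Theta-\Theta^\#$ and $\Theta'-\Theta'^\#$ are $\la d\theta L^{-1/2}$.
\end{itemize}

\subsection*{One sum evaluated in two ways}

Let $g=\left(\begin{smallmatrix}g_1&g_2/T\\ g_3&g_4\end{smallmatrix}\right)$ be random, where $(g_1,\dots,g_4)$ has a fixed smooth density supported close to $(1,0,0,1)$. A subscript $g$ means that an object is computed for $gX'$ and carried back to $X'$. The window of $\Psi'_g$ contains that of $\Psi$ and lies in the window of size $C''$.

Call $X'$ a \emph{neighbour} of $X$ if $X\cap X'$ has index $\ell$ in $X$ and index $\ell'$ in $X'$. Then $gX'$ has density $P\ell'/(\ell\det g)$. For all $\ell,\ell'$, the distribution of this number is dominated by one fixed measure of bounded mass on the densities $\asymp P$. So the averaged bounds above apply to $gX'$.

By working separately at $\ell$ and at $\ell'$ one checks two facts.
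\begin{itemize}
\item[(I)] If $(X,z,w)$ is a cell with $z\cdot w$ prime to $\ell\ell'$, then $(X',z,w)$ is a cell for exactly one neighbour $X'$.
\item[(II)] If $(X,u,\ell v)$ is a cell with $m=\ell u\cdot v$ prime to $\ell\ell'$, then $(X',\ell u,v)$ is a cell for exactly one neighbour $X'$. If the first cell has residue $\xi$, the second has residue $\xi/(\ell\ell')$.
\end{itemize}
Indeed, at $\ell$ the lattice $X'$ must be the sublattice containing $z$, respectively the one on which $v$ is integral. At $\ell'$ its dual must be the sublattice of $X^*$ containing $w$, respectively $\ell v$. Primitivity follows because the scalar products are units. Both maps are bijections and preserve the measure \eqref{cell}.

Take $\alpha=\beta1_{\ell'\nmid n}$ and consider
\[
\mathcal H=D^{-2}\,\E\sum_{X'}\sum_{z,u,w,v}\Pi(z,u)\,\alpha_{u\cdot w}\,\overline{\alpha_{z\cdot v}\,\Pi'_g(v,w)} .
\]
Here $X'$ runs over the neighbours of $X$. The vectors $z,u$ are primitive in $X$, with $z\in X'$ and $u\notin X'$. The vectors $w,v$ are primitive in $X'^*$, with $w\in X^*$ and $v\notin X^*$.

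These conditions make $z\cdot w$ and $\ell u\cdot v$ integers prime to $\ell$. Modulo $\ell'$ the pairing between $X$ and $X'^*$ has rank one. So in a non-zero term both numbers are prime to $\ell'$ as well. We may sum first over $u,v$ and use (I), or first over $z,w$ and use (II). This gives
\beq\label{two}
\mathcal H=\E\sum_{\rm(I)}\Theta^\#(X,z,w)\overline{\Theta'^\#_g(X',z,w)}
=\E\sum_{\rm(II)}\overline{\Xi(X,u,v)}\,\Xi'_g(X',u,v).
\eeq
Average over $\ell,\ell',g$. By (A)--(C) we may drop the signs $\#$ and replace $\alpha$ by $\beta$ on both sides, with an error $\la d\theta L^{-1/4}$. From now on $\alpha=\beta$.

In the first sum write $\Theta'_g=\Psi'_g-\Psi'_g(1-\Pi'_g)$. Let $\Psi^+$ be the matrix of $\beta$ for $X$, with the rows of $\Psi$ and the column window of $\Psi'_g$. The entry $D^{-1}\beta_{z\cdot w}$ is the same for $X$ and for $X'$. So $\Psi'_g$ contributes $\langle\Pi\Psi^+,\Pi\Psi^+(\beta1_{(n,\ell\ell')=1})\rangle$. By (B) this is on average $\|\Pi\Psi^+\|_2^2+o(d\theta)$, and $\|\Pi\Psi^+\|_2^2\ge d\theta$.

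For the remainder, each of the $O(L^2)$ neighbours $X'$ selects a block of $\Pi\Psi^+$. These blocks are disjoint, and their ranks do not exceed that of $\Pi$. Each is paired with a block of $\Psi'_g(1-\Pi'_g)$, whose rows lie in a sublattice of index $\ell'$ and whose columns lie in one of index $\ell$. Only rows active for $X$ matter, so by \eqref{act} we may replace $\Psi'_g$ by $\ddot\Psi'_g$. Apply \eqref{res} once to the rows and once to the columns, and then use \eqref{low}. The fourth powers of the Schatten $4$-norms of the latter blocks then have, on average, sum $\ll L^{-2}d\theta^2(\log T)^{-8}$. By H\"older's inequality the remainder is
\[
\ll\bigl(\Av_g\|\Pi\Psi^+\|_2^2\bigr)^{1/2}(L^2d)^{1/4}\bigl(L^{-2}d\theta^2(\log T)^{-8}\bigr)^{1/4}
=o\bigl(\Av_g\|\Pi\Psi^+\|_2^2\bigr).
\]

Thus the second sum in \eqref{two} has average real part $\gg d\theta$. Put
\[
Q=\|\Xi\|_2^2+\int_{P'\asymp P}\|\Xi'\|_2^2\,\frac{dP'}{P'} .
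\]
By (A) and Cauchy's inequality we can fix $\ell$ so that
\beq\label{corr}
\Bigl|\Av_{\ell',g}\E\sum_{\rm(II)}\overline\Xi\,\Xi'_g\Bigr|\ga Q\gg d\theta .
\eeq

\subsection*{The longer sequence}

Fix $m,\xi$. Regard $\Xi'$ as a function of $\s=(u_1,u_2,Tv_2/v_1)$ and $p=\log(P'/P)$. The Jacobian of $g\mapsto g(\s,p)$ at the identity is $\pm u_1^2+O(1/T)$. So $\Av_g$ is an integral operator in $(\s,p)$ whose kernel is smooth, uniformly in $T$. On the relevant compact set we therefore have a Fourier series
\[
\Av_g\Xi'_g=\sum_{\mathbf k,k}c_{\mathbf k,k}(m,\xi)\,e^{i(\mathbf k\cdot\s+kp)},\qquad
\frac1T\sum_{m,\xi}|c_{\mathbf k,k}|^2\ll\frac Q{(1+|\mathbf k|+|k|)^{20}},
\]
with $(\mathbf k,k)$ in a fixed lattice. One term, with $|\mathbf k|+|k|\la1$, contributes $\ga Q$ to \eqref{corr}.

Expand $\int\Xi\,e^{-i\mathbf k\cdot\s}d\varrho$ and $c_{\mathbf k,k}$ in the characters $\chi(\xi)$ modulo $m$, with coefficients $B(m,\chi)$ and $c(m,\chi)$. By \eqref{cell} and (II),
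\[
\frac1T\sum_m\varphi(m)\sum_{\chi\bmod m}|B(m,\chi)\,c(m,\chi)\,\mathcal L(\chi)|\ga Q,
\qquad\mathcal L(\chi)=\Av_{\ell'}\overline\chi(\ell')\ell'^{\,ik}.
\]
The corresponding sums of $|B|^2$ and of $|c|^2$ are $O(Q)$. Hence we may keep only the characters with $|\mathcal L(\chi)|\ga1$.

Passing to the primitive character changes $\mathcal L(\chi)$ by $O(L^{-1}\log T)$. Apply the large sieve to $\mathcal L(\chi)^r$, where $r=O(1)$ is so large that $L^r\ge m^2$ for all our $m$. It shows that only $\la1$ primitive characters remain. So one of them, $\chi$ of conductor $f$, accounts for $\ga Q$.

Define on the cells $(X,u,\ell v)$ the function $\Omega=1_{f\mid m}\chi(\xi)e^{i\mathbf k\cdot\s}$, and put
\beq\label{gam}
\gamma_m=\ell D\,\Av_\xi\int\Xi\,\overline\Omega\,d\varrho .
\eeq
We have shown that $\gamma$ is a sequence of length $\ell N$ with $\|\gamma\|^2\ga Q$.

\medskip
\noindent\emph{Proof of} (b). The function $\Xi$ vanishes unless the row $u$ of $\Psi$ is non-zero. No column of $\Psi$ is parallel to the longer primitive vector $\ell v$. So by Lemma~\ref{row}, for fixed $m$ and $\s$ the row is non-zero for a proportion $\la D^2/(Pb^2)\le T^{-\varepsilon}$ of the $\xi$. Cauchy's inequality in \eqref{gam} now gives $\|\gamma\|^2\la T^{-\varepsilon}Q$, a contradiction.\qed

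\medskip
\noindent\emph{Proof of} (a). View $\Xi$ as a matrix with rows $u$ and columns $\ell v$. Split it according to the dyadic size of its singular values. Those below $T^{-O(1)}$ may be ignored, and \eqref{gam} is linear in $\Xi$. So we may replace $\Xi$ by one piece and still have $\|\gamma\|^2\ga Q$. Its squared non-zero singular values lie in $[\theta_1,2\theta_1]$, say. It is defined like the original $\Xi$, with a projection $\Pi_1\le\Pi$ in place of $\Pi$. Since $Q\la\|\gamma\|^2\la\|\Xi\|_2^2\le\min(Q,2d\theta_1)$, we have
\beq\label{th1}
\|\gamma\|^2\la Q,\qquad\theta_1/Q\ga1/d\ga\nu .
\eeq

We check the hypotheses of (a) for $\gamma/\|\gamma\|$. First,
\[
|\Xi(X,u,v)|^2\le\Pi(u,u)\,D^{-2}\sum_z|\beta_{z\cdot v}|^2 .
\]
By Lemma~\ref{row} and $\theta\Pi\le\Psi\Psi^*$, the first factor has $\xi$-average $\la1/(P\theta)$. The remaining factor has $\xi$-average $\la P/D^2$. This follows from Lemma~\ref{row} applied to $\sqrt\ell\,\beta_{n/\ell}$, and from $|\beta_n|^2\le P$ for the term $z=u$. Thus $|\gamma_m|^2\la L^2/\theta$, and
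\[
|\gamma_m|^2/\|\gamma\|^2\la L^2/(d\theta^2)\la PL^{-98}.
\]

Next, $\Omega$ is an average of products of a unimodular function of the row and a unimodular function of the column. To see this, choose uniformly at random a unimodular function $\phi$ on the primitive vectors modulo $f$, subject to $\phi(\lambda z)=\chi(\lambda)\phi(z)$. On a cell $(X,z,w)$, the mean of $\overline{\phi(z)}\phi(w^\perp)$ is $1_{f\mid m}\chi(\xi)$. So entrywise multiplication by $\Omega$ does not increase $\|\cdot\|_4$. By \eqref{cell}, \eqref{gam} and H\"older's inequality,
\[
Q\la\langle\Xi,\Omega\Psi(\gamma)\rangle\le\|\Xi\|_{4/3}\|\Psi(\gamma)\|_4\le Q^{3/4}\theta_1^{-1/4}\|\Psi(\gamma)\|_4 .
\]
Hence $\nu(\gamma/\|\gamma\|;P)\ga\theta_1/Q\ga\nu$, by \eqref{act} and \eqref{th1}.

The inductive hypothesis now gives global $F,H$ of norm at most $1$, with $F$ tame, such that $|\E\,F\Psi(\gamma)H|^2\ga\theta_1$. Let $I(m)$ be the $\varrho$-integral of $FH$ over $z\cdot w=m$, averaged over the primitive residues with $\bar z\cdot\bar w\equiv m$. Two applications of \eqref{cell}, with \eqref{gam}, give
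\[
\E\,F\Psi(\gamma)H=\E\sum_{\rm cells}\Xi\,\overline\Omega\,I(m).
\]
By transitivity, for any cell $(X,z,w)$ with $z\cdot w=m$,
\[
I(m)=\int_{SL_2(\R)}\ \Av_{h\in GL_2(\Z/q\Z)}F(gz,h\bar z)\,H(g^{-\top}w,h^{-\top}\bar w)\,dg,
\]
where $dg$ is the Haar measure corresponding to $\varrho$. Only matrices $g$ with bounded entries and upper right entry $O(1/T)$ contribute. These form a set of measure $O(1)$.

We can therefore fix $g$, $h$ and $\phi$. We obtain a tame global $F_1$ supported on $\mathcal A_C$ and a random column vector $H_1$, both of norm at most $1$, with $|\E\,F_1\Xi H_1|^2\ga\theta_1$. But $\Xi=\Pi\Xi$, and $\Xi$ has operator norm at most $(2\theta_1)^{1/2}$. So $\|F_1\Pi\|_2\ga1$, and
\[
\|F_1\Psi(\beta)\|_2^2\ge\theta\|F_1\Pi\|_2^2\ga\nu
\]
by \eqref{dth}. Lemma~\ref{var} completes the induction.\qed

\section{Proof of Theorems 1 and 2}

We begin with Theorem~\ref{t2}. The mean value theorem for $S$ settles the case $T\le N$. The same theorem for $S^2$ settles the case $D\le T^\varepsilon$. So let $T^\varepsilon\le D\le\sqrt T$, and take $P=D$. Normalize $\|a\|=1$ and put $A=S/N$, $v=V/N$. We must prove
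\beq\label{goal}
R\la v^{-2}+T^{O(\varepsilon)}D^{-1}v^{-4}.
\eeq
The Hal\'asz--Montgomery inequality \cite[Ch.~8]{Mon} reads $Rv^2\la1+R/D$. It proves \eqref{goal} when $v^2\ge T^\varepsilon/D$, and the case $v<1/T$ is trivial. For the remaining $v$ it is enough to show that, for all $v'>0$,
\beq\label{meas}
{\rm meas}\{|t|\le T:|A(t)|\ge v'\}\la D^{1/2}v'^{-1}+T^{5\varepsilon}D^{-1}v'^{-4}.
\eeq
Indeed, we may translate the points into $[-T/2,T/2]$. Since $|A|$ is bounded by its convolution with a fixed rapidly decreasing function, $Rv$ is then at most a constant times the integral of $|A|$ over the set where $|t|\le T$ and $|A|\gg v$. Summing \eqref{meas} dyadically gives \eqref{goal}.

Consider first the $n$ with $b\le|a_n|<2b$, where $b\ge(DT^\varepsilon)^{1/2}$. On this set $\beta_n=a_nn/\varphi(n)$ is majorized, up to $T^{o(1)}$, by $b$ times its indicator. By Lemma~\ref{fourth} and part (b) of the Proposition, the corresponding part of $A$ has fourth moment $\la T^\varepsilon/D$. There are $O(\log T)$ such parts. So we may assume that $\|a\|\le1$ and $|a_n|^2\le DT^\varepsilon$.

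Fix a smooth $0\le W\le1$, supported on $[1/2,3]$ and equal to $1$ on $[1,2]$. Let $\mathcal W$ be the closed convex hull of the sequences $W(n/N)\omega(n)N/n$, with $\omega$ a wave of height at most $D$. It is invariant under conjugation and under unimodular scalars. Let $a'$ be the point nearest to $a$ in the convex set
\[
\mathcal K=\{x:\ |\langle x,h\rangle|\le D^{-1/2}\text{ for all }h\in\mathcal W\}.
\]
Then $\|a'\|\le1$, and $\Re\langle a-a',x\rangle\le\Re\langle a-a',a'\rangle\le1$ for $x\in\mathcal K$. By the bipolar theorem $a-a'\in D^{1/2}\mathcal W$. In particular $|a'_n|^2\ll DT^\varepsilon$.

Put $a^\flat_n=W(n/N)a'_n$, and let $A^\flat$ be its polynomial. Then $\sum a^\flat_n\omega(n)/n\ll D^{-1/2}$ for every wave $\omega$. For height at most $D$ this is the definition of $\mathcal K$. For larger height it follows from Cauchy's inequality, since the large sieve gives $\sum_{n\le3N}|\omega(n)|^2\ll N/D$.

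The sequence $\beta_n=T^{-\varepsilon}a^\flat_nn/\varphi(n)$ has $\|\beta\|\le1$ and $|\beta_n|^2\le P$. If $\nu(\beta;P)\ge T^\varepsilon/D$, part (a) of the Proposition contradicts Lemma~\ref{wave}. So $\nu(\beta;P)<T^\varepsilon/D$, and Lemma~\ref{fourth} gives
\[
\int_{-T}^T|A^\flat|^4\la T^{5\varepsilon}/D .
\]

Finally $a_n-a^\flat_n=W(n/N)(a_n-a'_n)$. By Lemma~\ref{tail} and convexity, $A-A^\flat=A_0+A_1$ with
\[
\int|A_0|\ll D^{1/2},\qquad\int_{-T}^T|A_1A|^2\la1/D .
\]
Where $|A|\ge v'$, one of $|A^\flat|,|A_0|,|A_1|$ is at least $v'/3$. This proves \eqref{meas}, and with it Theorem~\ref{t2}.

\medskip
For Theorem~\ref{t1} take $G=1$, so that $|S|\ll\sqrt N$. The set where $|S|^2\le D$ contributes $\ll TD^{p/2-1}$, by the mean value theorem. By Theorem~\ref{t2}, a range $V\le|S|<2V$ with $V^2\ge D$ contributes $\ll N^\varepsilon(NV^{p-2}+TDV^{p-4})$. This proves \eqref{mv} for $p\le4$. Larger $p$ follow from $p=4$ and $|S|\ll\sqrt N$.

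The first term of \eqref{mv} is attained by $a_n=1$. For the second we use Bourgain's example. Let $N$ be an integer, and let $a_n=1$ for $N<n\le N+cD$ and $a_n=0$ otherwise, with $c$ small. (If $cD<1$, take a single term.) We have $t\log(1+j/N)=tj/N+O(c^2)$ for $j\le cD$ and $t\le T$. So $|S(t)|\gg D$ when $t$ is within $N/D$ of a multiple of $2\pi N$. These $t$ have measure $\gg T/D$, and $G\asymp D$.\qed

\section{Proof of Theorems 3 and 4}

We use the classical zero detection argument \cite[\S11.2]{Ivi}, with the fourth moment of $\zeta$ and Heath-Brown's twelfth moment \cite{HB}. It gives the following. Fix $1/2<\sigma<1$ and a small $\delta>0$, and let $T^{1/2}\le Z\le T$. Then
\[
N(\sigma,T)\ll T^{O(\delta)}\bigl(1+R+\min(TZ^{1-2\sigma},\,T^2Z^{3-6\sigma})\bigr).
\]
Here $R$ counts points $t\ll T$, at mutual distances at least $1$, where some polynomial of length $K$ with coefficients bounded by $1$ has modulus $\ga K^\sigma$, and $T^\delta\le K\la Z^{1/2}$.

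A bounded power of this polynomial has length $M$ with $Z^{2/3}\le M\la Z$. Apply Theorem~\ref{t2} and the mean value theorem to a dyadic part of it. If $Z\ge T^{3/4}$, then $M\ge\sqrt T$ and we get
\beq\label{R}
R\la M^{2-2\sigma}+\min\bigl(T^{1/2}M^{3-4\sigma},\,TM^{1-2\sigma}\bigr).
\eeq

For $\sigma\ge3/4$ take $Z=T^{3/(4\sigma)}$. Both $Z^{2-2\sigma}$ and $T^{1/2}Z^{2(3-4\sigma)/3}$ equal $T^{3(1-\sigma)/(2\sigma)}$, and $T^2Z^{3-6\sigma}$ is no larger.

For $\sigma\le3/4$ take $Z=T$. The minimum in \eqref{R} is largest at $M=T^{1/(4-4\sigma)}$, where it equals $T^{(5-6\sigma)/(4-4\sigma)}$. This is at least $T^{2-2\sigma}$, which bounds the other terms.

Uniformity in $\sigma$ follows from monotonicity. The inequality $(5-6\sigma)/(4-4\sigma)\le\frac94(1-\sigma)$ is equivalent to $(3\sigma-2)^2\ge0$. This proves Theorem~\ref{t3}.

\medskip
For $\sigma\ge9/10$ we also have Huxley's bound $N(\sigma,T)\ll T^{2(1-\sigma)}(\log T)^{O(1)}$ \cite{Hux}. Combine it with Theorem~\ref{t3} and the Vinogradov--Korobov zero-free region. For every $B$, summing over the non-trivial zeros, we obtain
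\[
\sum_{|\Im\rho|\le x^{4/9-\delta}}x^{\Re\rho-1}+\sum_{|\Im\rho|\le x^{8/9-\delta}}x^{2\Re\rho-2}\ll_{B,\delta}(\log x)^{-B}.
\]
By the truncated explicit formula, as in \cite[\S13]{GM}, the first sum controls the relative error in \eqref{pnt} for $\vartheta>5/9+\delta$. The second controls its mean square for $\vartheta>1/9+\delta$. This proves the first two assertions of Theorem~\ref{t4}. It also shows that, for intervals of any fixed length at least $x^{1/9+2\delta}$, the exceptional starting points in $[x,2x]$ number $O(x(\log x)^{-B})$.

For \eqref{gm} fix $m=h\pm n$. Apart from $O(H)$ values of $m$, the variable $n$ then runs over a full interval of length $H\ge Y^{1/9+\varepsilon}$. The sum of $\Lambda(n)$ over it is $(1+o(1))H$, except for $O(Y(\log x)^{-3})$ values of $m$. All exceptional $m$ together contribute $o(HY)$. The variable $m$ runs over an interval of length $(1+o(1))Y$ near $x$, on which $\sum\Lambda(m)\sim Y$. This proves Theorem~\ref{t4}.\qed

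\end{document}
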